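\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Om}{\Omega}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\textbf{Infinitely many periodic solutions of wave equations for full measure sets of frequencies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study small time-periodic solutions of
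\begin{equation}\label{main}
u_{tt}-u_{xx}+f(x,u)=0,\qquad u(t,0)=u(t,\pi)=0,
\end{equation}
where $f=O(u^2)$ is analytic in $u$. All the linear oscillations have period $2\pi$, so the problem is completely resonant. For a large class of nonlinearities we prove that \emph{almost every} frequency in a one-sided neighbourhood of $\omega=1$ carries \emph{infinitely many} solutions. They are analytic in time and share the same minimal period and the same leading profile.

For a null set of frequencies, solutions were found by Bambusi and Paleari \cite{BP} and by Berti and Bolle \cite{BB1,BB2}. Cantor sets of positive measure were reached in \cite{GMP} and \cite{BB3}. The method of \cite{BB3}, which goes back to \cite{CW}, needs a non-degenerate solution of the $0$th order bifurcation equation. Baldi and Berti \cite{BaB} found one for $f=a_2u^2+a_3(x)u^3+\dots$ and for $f=a_4u^4+\dots$. For each large $n$ they obtained a family $\delta\bar v_n+O(\delta^2)$ of solutions, with $\delta$ in a Cantor set of density one at $0$. In \cite{BB4} non-degeneracy is dispensed with for generic nonlinearities.

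All these results omit an open set of frequencies and give finitely many solutions for each remaining one. For $f=\pm u^3$, the computations of Ficek and Maliborski \cite{FM} (see also \cite{AK}) show thin side branches along which a high mode is excited, and suggest that no frequency is really missing.

We construct Cantor families of this kind and use them to fill the gaps. Given a fraction $J/L$, we add to the profile $\delta\bar v_n$ a fast wave $\cos Lt\,\sin Jx$. Its amplitude acts on the other modes like a mass, and so moves the small divisors, while the frequency varies only by $O(L^{-2})$. In this way we reach a fixed proportion of an $L^{-2}$-neighbourhood of $J/L$. A density argument familiar in metric Diophantine approximation \cite{Ca} then gives almost every frequency. The small divisors are handled by the contraction principle alone, which is close in spirit to \cite{AS}.

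\subsection{Main results}

Brackets $\la\ \ra$ denote mean values. We assume that
\[
f(x,u)=\sum_{q\ge p}a_q(x)u^q,\qquad p\ge2,\qquad \sum_q\|a_q\|_{H^1}\rho^q<\infty\ \text{ for some }\rho>0,
\]
and that, for some odd $r$ with $p\le r\le 2p-1$,
\begin{equation}\label{sym}
a_q(\pi-x)=(-1)^qa_q(x)\quad(q<r),\qquad (\la a_r\ra,\kappa)\ne(0,0).
\end{equation}
Here $\kappa:=\la a_p(-\partial_{xx})^{-1}a_p\ra$, with Dirichlet conditions, if $p$ is even and $r=2p-1$. Otherwise $\kappa:=0$.

Every analytic $f(u)=O(u^2)$, $f\not\equiv0$, satisfies \eqref{sym}: take for $p$ its order, and for $r$ the smaller of $2p-1$ and its lowest odd exponent. So do the nonlinearities of \cite{BaB}, with $(p,r)=(2,3)$ or $(4,7)$. We consider three cases, each with a sign $s$.
\begin{itemize}
\item[(A)] $\kappa=0$. Then $s:=\operatorname{sign}\la a_r\ra$.
\item[(B)] $\kappa>0$ and $\la a_r\ra=0$. If $p=2$ we also ask that $a_2$ be constant and $a_3(\pi-x)=-a_3(x)$. Then $s:=-1$.
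\item[(C)] $\kappa>0$ and $\beta:=\la a_r\ra/(p\kappa)$ lies outside a countable set $\mathcal E_p$, which depends only on $p$. Then $s:=\operatorname{sign}(\beta-\frac12)$. If $p=2$ and $0<\beta<\frac12$, both signs are allowed.
\end{itemize}
In particular all the powers $f=\pm u^p$, $p\ge2$, are included. Let
\[
V_n:=\Big\{v=\sum_{l\ge1}v_l\cos lt\,\sin nlx\ \Big|\ \sum|v_l|<\infty\Big\}.
\]

\begin{theorem}\label{thm}
Assume (A), (B) or (C). There is $n_0$ such that for every $n\ge n_0$ there exist $\bar v_n\in V_n$ of minimal period $2\pi$, constants $\delta_0,C>0$, and a set $\mathcal C_n\subset(0,\delta_0)$ with
\[
\operatorname{meas}\big((0,\delta_0)\setminus\mathcal C_n\big)=0,
\]
having the following property. Let $\delta\in\mathcal C_n$ and $\omega:=\sqrt{1+s\delta^{r-1}/n^2}$. Then there is a sequence of functions $u_1,u_2,\dots$, even, $2\pi$-periodic and analytic in $t$, such that
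\begin{itemize}
\item[(i)] $\sup|u_i-\delta\bar v_n|\le C\delta^2$;
\item[(ii)] $u_i(n\omega t,x)$ is a classical solution of \eqref{main} of minimal period $2\pi/(n\omega)$;
\item[(iii)] $\|\partial_tu_i\|_{L^2}\to\infty$. In particular infinitely many of these solutions are geometrically distinct.
\end{itemize}
If $p=r$ and $a_r$ is constant, one can take $n_0=1$.
\end{theorem}

\begin{corollary}[Multiplicity]
Fix $N\ge n_0$. For almost every $\omega$ close enough to $1$ with $s(\omega-1)>0$, and for each $n=n_0,\dots,N$, equation \eqref{main} has infinitely many geometrically distinct solutions of minimal period $2\pi/(n\omega)$ and amplitude $O(|\omega-1|^{1/(r-1)})$.
\end{corollary}

\begin{proof}
The maps $\delta\mapsto\omega$ are diffeomorphisms, and a finite union of null sets is null.
\end{proof}

\begin{remark}
We do not obtain \emph{every} frequency. We also leave out the values $\beta\in\mathcal E_p$, and the case $p=2$, $\la a_3\ra=0$ beyond (B). Estimate (i) is in the uniform norm, and by (iii) it cannot hold in $H^1$ for the whole sequence. So Theorem \ref{thm} does not contain the statement of \cite{BaB} on smooth curves in analytic norms. Nor does it contradict the count $O(|\omega-1|^{-1/2})$ expected in \cite{BB1}, where smallness involves the $H^1$ norm.
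\end{remark}

The proof rests on non-degeneracy and on a twist condition, which we now describe. With $\Om:=n\omega$ we have to solve
\begin{equation}\label{resc}
\Om^2u_{tt}-u_{xx}+f(x,u)=0,\qquad u(t,0)=u(t,\pi)=0,
\end{equation}
among even $2\pi$-periodic functions of $t$. Let $\square^{-1}$ vanish on $V_n$ and invert $n^2\partial_{tt}-\partial_{xx}$ on its orthogonal complement. Put $\iota:=1$ if $r=2p-1$, and $\iota:=0$ otherwise.

For $v\in V_n$ and $y\in V_1$, regarded as functions of independent variables, let $H_q:=\sum_i\binom qi\la y^i\ra v^{q-i}$ be the average of $(v+y)^q$ in the variables of $y$. Odd moments of $y$ vanish. Define
\begin{align*}
G(v,y)&:=\frac{\la a_rH_{r+1}\ra}{r+1}-\frac\iota2\la a_pH_p\,\square^{-1}(a_pH_p)\ra,\\
M(v,y)&:=r\la a_rH_{r-1}\ra-\iota p(p-1)\la a_pH_{p-2}\,\square^{-1}(a_pH_p)\ra .
\end{align*}
Gradients are taken for the scalar product $\la uu'\ra$. The $0$th order bifurcation equation is the case $y=0$ of
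\begin{equation}\label{bif}
s\,v_{tt}+\nabla_vG(v,y)=0 .
\end{equation}
Let $\bar v$ be a non-degenerate solution for $y=0$, meaning that the linearized equation has trivial kernel in $V_n$. Let $e:=\cos t\sin x$, and let $v(\alpha)$ be the continuation of $\bar v$ to $y=\alpha e$. The functions
\[
m(\alpha):=M(v(\alpha),\alpha e),\qquad \tilde m(\alpha):=\frac4\alpha\la\nabla_yG(v(\alpha),\alpha e)\,e\ra
\]
are even and analytic. They agree at $0$, because $G(v,y)=G(v,0)+\frac12M(v,0)\la y^2\ra+O(y^4)$.

\begin{definition}
$\bar v$ is a \emph{twist solution} if it is non-degenerate and $m(0)\,m''(0)\,\tilde m''(0)\ne0$.
\end{definition}

Theorem \ref{thm} follows from the next two statements.

\begin{proposition}\label{p1}
Let $n\ge1$, and let $\bar v\in V_n$ be a twist solution of minimal period $2\pi$. Then the conclusion of Theorem \ref{thm} holds for this $n$, with $\bar v_n=\bar v$.
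\end{proposition}

\begin{proposition}\label{p2}
In cases (A), (B), (C) such a solution exists for all large $n$. It exists for all $n$ if $p=r$ and $a_r$ is constant.
\end{proposition}

\section{Solutions carrying a fast wave}

In this section we prove Proposition \ref{p1}. The constants $c,C$ and those in $O(\cdot)$ depend only on $f,n,\bar v$. We write $O(\mu^\infty)$ for a quantity that is $O(\mu^N)$ for every $N$.

A \emph{site} is a pair $k=(l,j)$ of positive integers. We put $e_k:=\cos lt\sin jx$ and $u_k:=4\la ue_k\ra$. Let
\[
\cD_\gamma:=\{\Om\mid \dist(\Om l,\Z)\ge\gamma l^{-2}\ \ \forall l\ge1\}.
\]

\begin{lemma}\label{key}
Let $\delta>0$ be small, $\mu:=\delta^{r-1}$, and suppose $\Om_*:=\sqrt{n^2+s\mu}\in\cD_\gamma$. Let $J/L$ be a convergent of $\Om_*$, with $L$ large depending on $\delta,\gamma$. Then there is a compact set $\mathcal O\subset[\Om_*-2L^{-2},\Om_*+2L^{-2}]$, of measure at least $c\mu\delta^2L^{-2}$, such that for each $\Om\in\mathcal O\cap\cD_\gamma$ problem \eqref{resc} has a classical solution, analytic in $t$, with
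\[
\sup|u-\delta\bar v|\le C\delta^2,\qquad u_{(L,J)}\ge\delta^2 .
\]
The smallness required of $\delta$ does not depend on $\gamma$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p1}]
Write $\Om^2=n^2+s\delta^{r-1}$, with $\delta<\delta_0$. Let $\mathcal B_i$ be the set of $\Om$ for which there is no classical solution, analytic in $t$, with $\sup|u-\delta\bar v|\le2C\delta^2$ and $\|u_t\|_{L^2}\ge i$.

Suppose $\mathcal B_i$ is not null. Then $\mathcal B_i\cap\cD_\gamma$ is not null for some $\gamma>0$, so it contains a point $\Om_*$ of outer density one. For large $L$ the set $\mathcal O$ of Lemma \ref{key} is disjoint from $\mathcal B_i\cap\cD_\gamma$, since its solutions satisfy $\|u_t\|_{L^2}\ge cL\delta^2$. But $\mathcal O$ fills a fixed proportion of an interval shrinking to $\Om_*$, a contradiction.

Hence $\bigcup_i\mathcal B_i$ is null. The minimal period is $2\pi$ because, by (i), any given finite set of nonzero coefficients of $\bar v$ gives nonzero coefficients of $u$ for small $\delta$.
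\end{proof}

We turn to Lemma \ref{key}. Note that $\mu\le\delta^2$. The number $L$ is always chosen last, and $o(1)$ refers to $L\to\infty$ with $\delta$ and $\gamma$ fixed.

\subsection{The small divisors}

Let $m_0:=m(0)$, and let $\alpha_0<|m_0|/4$ be a small constant. We parametrize the frequency by
\[
\Om^2=\frac{J^2+\mu\tau}{L^2},\qquad|\tau-m_0|\le\alpha_0,
\]
and put $D_k:=j^2-\Om^2l^2$. Then $D_{(L,J)}=-\mu\tau$ and $D_{(1,n)}=-s\mu+O(L^{-2})$. Since $|j-\Om l|\le|D_k|/(\Om l)$, any two sites satisfy
\begin{equation}\label{det}
|lj'-l'j|\le\Om^{-1}\big(|D_k|\,l'/l+|D_{k'}|\,l/l'\big).
\end{equation}
So two non-parallel sites with $|D|\le\frac14$ have $l'\ge3l$ or $l\ge3l'$.

Let $\Lambda:=\mu^{-2/3}$. Let $\cP$ consist of the sites $b(1,n)$ and $b(L,J)$ with $1\le b\le\Lambda$. The other sites on these two lines have $|D_k|>1$. Let $\cS$ be the set of $k\notin\cP$ such that $|D_k|\le\frac14$ for some $\tau$. We measure time frequencies by
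\[
d(l):=\min\{|a|+|b|\mid l=a+bL,\ a,b\in\Z\},\qquad |l|/L\le d(l)\le|l| .
\]

Choose $L_*>\max\{\mu^{-12},(4/\gamma)^{12}\}$ such that, for $\Om=\Om_*$, no site with $L_*/2\le l\le L_*$ has $|D_k|\le\frac14$. This is possible by \eqref{det}, since each line through the origin contains finitely many sites with $|D_k|\le\frac14$. We call $k\in\cS$ \emph{near} if $d(l)\le L_*$, and \emph{far} otherwise. For far $k$ we put, with $c_1>0$ a small constant,
\[
h_k:=\min\{d(l)^{1/12},\ c_1|lJ-jL|/\mu\}\ge c/\mu .
\]

\begin{lemma}\label{geo}
The following hold for large $L$.
\begin{itemize}
\item[(a)] Given $A$, if $L$ is large enough and $k\in\cS$, neither $l$ nor $2l$ has the form $a+bL$ with $|a|\le A$, $1\le|b|\le A$. All $k\in\cS$ have $d(l),d(2l)\ge c/\mu$. Near sites have $l<L_*/2$, and distinct near sites have $|l-l'|\ge c/\mu$.
\item[(b)] Let $\Om\in\cD_\gamma$, let $k$ be far and $k'\ne k$, and suppose $|D_k|,|D_{k'}|\le\frac14$. Then $d(l\pm l')\ge h_k$.
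\item[(c)] For $X\ge c/\mu$, at most $CX^{36}$ far sites have $h_k\le X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\nu l=a+bL$ with $\nu\in\{1,2\}$ and $a,b$ as stated, then $\nu j-bJ-\Om a=o(1)$. As $\Om_*$ is irrational, $a=0$ and $\nu j=bJ$. So $k$ is a multiple of $(L,J)$, which is impossible in $\cS$.

Next, a site with $|D_k|\le\frac14$ and $j\ne nl$ has $l|\Om-n|\ge\frac12$, hence $l\ge c/\mu$. This gives the bounds on $d(l)$ and $d(2l)$, and near sites have $l<L_*/2$ by the choice of $L_*$. Parallel near sites differ by a multiple of a primitive site, which also has $l\ge c/\mu$. Non-parallel ones have ratio at least $3$.

(b) Replacing $k'$ by $-k'$ if necessary, suppose $l'-l=a+bL$ with $|a|+|b|<h_k$. Then $l'\ne l$, since $k'\ne k$.

If $l\ge L^3$, then $|l'-l|\le l^{5/12}$. So $\gamma l^{-5/6}\le\dist(\Om(l'-l),\Z)\le3/l$, which is false for large $L$.

If $l<L^3$, put $H:=d(l)<L^3$. Then $|l'|\ge H/2$ and
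\[
|j'-j-bJ-\Om a|\le3/H+|b|/L\le4H^{-1/4}<\gamma H^{-1/6}.
\]
Since $|a|<H^{1/12}$, this forces $a=0$ and $k'=k+b(L,J)$, with $b\ne0$. Put $\Delta:=|lJ-jL|\ge1$ and $Q:=jJ-\Om^2lL$. The identity $Q^2=\Om^2\Delta^2+D_kD_{(L,J)}$ gives $|Q|\ge\Delta/2$. From $D_{k'}-D_k=2bQ-b^2\mu\tau$ we then get $|b|\ge\Delta/(2\mu|\tau|)$. This contradicts $|b|<h_k$ if $c_1$ is small.

(c) There are $O(X^{24})$ values of $l$ with $d(l)\le X^{12}$, and each has at most $2+d(l)$ values of $j$ in $\cS$. For the remaining sites $\Delta\le X$. The number $lJ-jL$ determines $l$ modulo $L$. Moreover $\Delta/L\ge c\mu l/L^2-1/l$ gives $l\le C\Delta L/\mu$. So there are $O(X^3)$ such sites.
\end{proof}

The near sites for which, at $\Om=\Om_*$,
\[
|D_k+\mu m_0|\le\mu|m_0|/100
\]
are grouped into \emph{bands}, one for each line through the origin. If $l_B$ is the least time frequency in a band $B$, then all its sites have $l\le1.011\,l_B$. We put $h_B:=l_B/4$.

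A \emph{block} is a band or a single far site. Every block has $h_B\ge c/\mu$ and at most $4h_B$ elements. By Lemma \ref{geo}(c), the numbers $\gamma_B:=h_B^{-40}$ satisfy
\begin{equation}\label{sum}
\sum_B(\#B)\,\gamma_B\le C\mu^4 .
\end{equation}
The remaining near sites, together with $\cP\setminus\{(L,J)\}$, form the finite set $\cT$ of \emph{tame} sites.

\subsection{The range equation}

A \emph{weight} is an even function $w:\Z\to[1,\infty)$ with $w(l+l')\le w(l)w(l')$. For $u=\sum u^l(x)e^{\mathrm ilt}$ with continuous $u^l$, the norm $\|u\|_w:=\sum w(l)\sup|u^l|$ is an algebra norm. For $Y=\sum Y_ke_k$ we put $|Y|_w:=\sum w(l)|Y_k|\ge\|Y\|_w$. The subscript $\lambda$ refers to the weight
\[
w_\lambda(l):=\exp\big(\lambda\sqrt{d(l)}+d(l)/L_*\big).
\]
Functions with finite $w_\lambda$-norm are analytic in $t$.

Fix an even Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $[-\frac18,\frac18]$ and to $0$ outside $[-\frac14,\frac14]$. Put $\chi_k:=1$ on $\cP$ and $\chi_k:=\chi(D_k)$ elsewhere. Define
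\[
\cR e_k:=\frac{1-\chi_k}{D_k}\,e_k,
\]
also for $l=0$. Let $\cR^l$ be the action of $\cR$ on the $l$th time mode, an operator on $C[0,\pi]$. Summing over $j$ gives
\[
\|\cR^l\|\le C,\qquad\Lip_\tau\cR^l\le C\mu l^2/L^2 .
\]
The terms other than that of the integer $j$ nearest to $\Om|l|$ have total norm $O(\log(2+|l|)/(1+|l|))$.

For any weight and $\|Y\|_w\le c$, the equation
\[
u=Y-\cR f(x,u)
\]
is solved by contraction. We put $F(Y):=f(x,u)$. This map is holomorphic, its first two derivatives are bounded, and $\|F(Y)\|_w\le C\|Y\|_w^p$. The constants do not depend on $w$. If $Y$ is supported on $\cP\cup\cS$, $|Y|_1\le c$, and
\begin{equation}\label{red}
D_kY_k+\chi_kF_k(Y)=0\qquad(k\in\cP\cup\cS),
\end{equation}
then $u$ solves \eqref{resc}. The solution is classical, because the equation expresses $u_{xx}$ as a continuous function.

The derivative is the symmetric operator
\[
T:=F'(Y)=W(1+\cR W)^{-1},\qquad W:=\partial_uf(x,u).
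\]
Let $T^{l',l}$ be its component from time mode $l$ to time mode $l'$. If $\|Y\|_w=O(\delta)$, the Neumann series gives
\begin{equation}\label{dec}
\sum_iw(i)\sup_l\|T^{l+i,l}\|\le C\delta^{p-1}.
\end{equation}
In this norm $T$ is a holomorphic function of $Y$, with bounded derivative.

Variations of $\tau$ cost two powers of $d$, because $|l|/L\le d(l)$. At fixed $Y$ they satisfy, to first order,
\[
\dot F=-T\dot\cR F,\qquad \dot T=(1+W\cR)^{-1}\dot W(1+\cR W)^{-1}-T\dot\cR T .
\]
Recall that $\delta^{2p-2}\le\mu$. Hence, if $\|Y\|_{\lambda+1/2}=O(\delta)$,
\begin{equation}\label{lip}
\Lip_\tau F\le C\mu\delta^r\ \text{ in }\|\ \|_\lambda,\qquad
\sum_iw_\lambda(i)\sup_l\frac{\Lip_\tau T^{l+i,l}}{(1+|l|/L)^2}\le C\mu^2 .
\end{equation}

\begin{lemma}\label{avg}
Let $v\in V_n$ and $y\in V_1$ have complex coefficients, vanishing for indices larger than $\Lambda$. Put $Z:=v(t,x)+y(Lt,Jx)$.
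\begin{itemize}
\item[(i)] Let $w\le w_4$ and $|Z|_w=O(1)$. On $\cP$, the coefficients of $F(\delta Z)$ are those of $\delta^r\nabla_vG(v,y)$ and $\delta^r\nabla_yG(v,y)$, up to $O(\delta^{r+1})$ in $|\ |_w$.
\item[(ii)] Let $|Z|_1=O(1)$ and $k\in\cS$. Then
\[
F'(\delta Z)_{kk}=\mu\big(M(v,y)+O(\delta+\min\{1,|D_k|\})\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
From $u=\delta Z-\delta^p\cR(a_pZ^p)+O(\delta^{p+1})$ we get
\begin{align}
F&=\sum_{q\le r}\delta^qa_qZ^q-\iota\delta^rp\,a_pZ^{p-1}\cR(a_pZ^p)+O(\delta^{r+1}),\label{F}\\
W&=\sum_{q\le r}q\delta^{q-1}a_qZ^{q-1}-\iota\mu p(p-1)a_pZ^{p-2}\cR(a_pZ^p)+O(\mu\delta).\label{W}
\end{align}
The powers of $Z$ here are trigonometric polynomials of degree $O(\Lambda)$ in $(t,nx,Lt,Jx)$. By the Riemann--Lebesgue lemma, up to $o(1)$ we may compute their integrals against continuous functions of $x$ as if $(Lt,Jx)$ were independent variables.

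The map $(t,x)\mapsto(t+n\pi,\pi-x)$ changes the sign of $v$. So \eqref{sym} gives $\la a_qH_{q\pm1}\ra\equiv0$ for $q<r$. Hence the terms $q<r$ contribute $o(1)$ to $\la W\ra$ and to the coefficients of $F$ on the two lines.

If $\iota=1$, we claim that
\begin{equation}\label{R}
\cR(a_pZ^p)=\square^{-1}(a_pH_p)+O(\mu).
\end{equation}
The components of $a_pZ^p$ on the two lines are $o(1)$, as just seen. Apart from these components, $\cR^{a+bL}=o(1)$ for $b\ne0$, because $\Om_*$ is irrational. For $b=0$, the operator $\cR^a$ is within $O(\mu)$ of the corresponding component of $\square^{-1}$. That component is compact, so it sends the terms oscillating in $Jx$ to $o(1)$. This proves \eqref{R}. Part (i) follows, and so does $\la W\ra=\mu(M+O(\delta))$.

For (ii), use \eqref{W} and \eqref{R} to replace $W$, up to $O(\mu\delta)$, by a sum of terms
\[
\delta^{p-1}g(x)\,e^{\mathrm i(a+bL)t+\mathrm i(a'n+b'J)x}.
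\]
The indices are $O(\Lambda)$, and $\sum(1+a^2+b^2)\|g\|_{H^1}\le C$. By Lemma \ref{geo}(a), for such indices
\begin{equation}\label{osc}
|2j+a'n+b'J|\ge c\,d(2l+a'+b'L)-C\ge c/\mu .
\end{equation}
Also $T^{l,-l}=O(\mu^\infty)$, by \eqref{dec}. Therefore
\[
T_{kk}=\frac2\pi\int_0^\pi\sin jx\,\Big(W^0-\sum_iW^{-i}\cR^{l+i}W^i\Big)\sin jx\,dx+O(\mu\delta).
\]
By \eqref{osc} and an integration by parts, $W^0$ contributes $\la W\ra+O(\mu\delta)$. The sum contributes $O(\mu)$, so it remains to improve this bound when $|D_k|$ is below a small constant.

For $i=a+bL$ put $h=(h_1,h_2):=a(1,n)+b(L,J)$. Then $|l+i|\ge c/\mu$, and the integer nearest to $\Om(l+i)$ is $j+h_2$. Let $\varrho(D):=(1-\chi(D))/D$, which is odd, bounded and Lipschitz. Using \eqref{osc} again, the sum contributes
\[
-\sum_i\varrho(D_{k+h})\Big(\frac1\pi\int_0^\pi W^i\cos h_2x\,dx\Big)^2+O(\mu\delta).
\]
The square is even in $i$, so we pair $h$ with $-h$. If $ab=0$, the identity $D_{k+h}+D_{k-h}=2D_k+2D_h$ gives
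\[
|\varrho(D_{k+h})+\varrho(D_{k-h})|\le C|D_k|+C\mu(a^2+b^2).
\]
If $ab\ne0$, then $|j\pm h_2-\Om(l\pm i)|\ge c\mu$, while $|l\pm i|\to\infty$ uniformly in $k$ by Lemma \ref{geo}(a). So $\varrho(D_{k\pm h})=o(1)$. This proves (ii).
\end{proof}

\subsection{The tame equations}

We prescribe $Y_{(L,J)}=\delta\alpha$ and leave the equation at $(L,J)$ for the end. Let $K\ge1$ be a constant to be chosen, and let $I:=[K\delta,2K\delta]$. The constants in the next lemma do not depend on $K$, provided $\delta$ is small in terms of $K$.

\begin{lemma}\label{two}
For complex $|\alpha|\le\alpha_0$, the equations \eqref{red} on $\cP\setminus\{(L,J)\}$ have a solution $Y^0(\tau,\alpha)$ supported on $\cP$, with
\[
Y^0_{(L,J)}=\delta\alpha,\qquad|Y^0-\delta\bar v|_4\le C\delta(\delta+|\alpha|).
\]
It is holomorphic in $\alpha$, and Lipschitz in $(\tau,\alpha)$ for $|\ |_3$ with constant $O(\delta)$. The linearization of these equations has inverse of norm at most $C/\mu$, for every weight $w\le w_4$. For $\alpha\in I$,
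\begin{align}
-\mu\tau\delta\alpha+F_{(L,J)}(Y^0)&=\delta^r\alpha\,\big(\tilde m(\alpha)-\tau+E\big),\label{E}\\
F'(Y^0)_{kk}&=\mu\big(m(\alpha)+E_k\big)\qquad(k\in\cS).\label{Ek}
\end{align}
Here $E$ and its Lipschitz constants in $\tau,\alpha$ are $O(\delta)$. As long as $|D_k|\le\delta$, also $E_k$ and $\Lip_\alpha E_k$ are $O(\delta)$, and $\Lip_\tau E_k\le C\delta(1+l/L)^2$.
\end{lemma}

\begin{proof}
Write $Y^0=\delta(v+y(Lt,Jx))$, with $y=\alpha e+y^\perp$ and $y^\perp$ orthogonal to $e$. Let $\mathcal K:=(-\partial_{tt})^{-1}$. By Lemma \ref{avg}(i), and since $\Lambda^{-2}\le\delta$, the equations are a holomorphic $O(\delta)$ perturbation of
\begin{equation}\label{lim}
sv=\mathcal K\nabla_vG(v,y),\qquad\tau y^\perp=\mathcal K(\nabla_yG(v,y))^\perp .
\end{equation}

The function $\bar v$ is analytic. Indeed, for large $N$ its modes above $N$ solve a contraction in the weight $e^{|l|/N}$, as in \cite{BB3}. So $|\bar v|_4=O(1)$.

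At $(\bar v,0)$ and $\tau=m_0$, the linearization of \eqref{lim} is block diagonal. On the $b$th mode of $y^\perp$ it is $m_0(1-b^{-2})$, with $b\ge2$. On $V_n$ it is $s$ times the identity plus a compact operator, and it is injective. Its inverse is bounded uniformly in $w\le w_4$: on modes above a large constant the compact part is small, and on the other modes all these norms are uniformly equivalent.

The implicit function theorem now gives $Y^0$ and the bound on the inverse. Moreover $(v,y)$ is within $O(\delta)$ of the solution of \eqref{lim}. For that solution $y^\perp=O(\alpha^3)$. Hence it satisfies
\[
M=m(\alpha)+O(\alpha^4),\qquad4\la\nabla_yG\,e\ra=\alpha\big(\tilde m(\alpha)+O(\alpha^4)\big).
\]

To estimate Lipschitz constants, regard the $\tau$ occurring in the divisors on $\cP$ as a complex parameter, independent of the real $\tau$ occurring in $\cR$. All the errors are holomorphic in this parameter and in $\alpha$, on a fixed polydisc, so Cauchy's estimates apply. By \eqref{lip}, the dependence through $\cR$ adds $O(\mu)$ to the Lipschitz constants of $(v,y)$ and of $\delta^{-r}F$. It adds $O(\mu)(1+l/L)^2$ to that of $\mu^{-1}F'_{kk}$. With Lemma \ref{avg}(ii), this gives \eqref{Ek}.

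For \eqref{E} we must also divide by $\alpha$. At $\alpha=0$, first solve the equations on the line of $(1,n)$ with $y=0$. Then $F(\delta v)$ is bounded in the weight $e^{\sqrt{|l|}}$, so its coefficients at the sites $b(L,J)$ are $o(1)$. Hence the left side of \eqref{E} is $o(1)$ at $\alpha=0$. Subtracting this value, we can divide by $\alpha$ within holomorphic functions. The contribution of the dependence through $\cR$ becomes $O(\mu/\alpha)=O(\delta)$.
\end{proof}

\begin{lemma}\label{tame}
Let $w\le w_3$, and let $z$ be supported on the blocks, with $|z|_w\le\mu^3$. The equations \eqref{red} on $\cT$ have a solution $Y=Y(\tau,\alpha,z)$, equal to $z$ on the blocks and to $\delta\alpha$ at $(L,J)$, such that
\[
|Y-Y^0|_w\le C\mu^{-1}|z|_w+O(\mu^\infty).
\]
It is holomorphic in $(\alpha,z)$ and independent of $w$. The linearization $\mathcal L:=(D+\chi F'(Y))_{\cT\cT}$ has inverse of norm at most $C/\mu$. If $|z|_2\le\mu^3/2$, then $Y$ and $F(Y)$ are Lipschitz in $(\tau,\alpha)$ for the weight $w_{3/2}$, with constant $\mu^{-C}$.
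\end{lemma}

\begin{proof}
Consider $\mathcal L$ at $Y^0$. By Lemma \ref{geo}(a), and by \eqref{dec} for $w_4$, its off-diagonal entries involving a near site form an operator of norm $O(\mu^\infty)$ in $|\ |_w$. Its diagonal entries at tame near sites have modulus at least $c\mu$. This follows from Lemma \ref{avg}(ii) and the definition of the bands, if $\alpha_0$ is small. With Lemma \ref{two} we get $\|\mathcal L^{-1}\|\le C/\mu$.

The error of $Y^0$ in the equations on $\cT$ is supported on near sites, so it is $O(\mu^\infty)$ in $|\ |_3$. Since $F''$ is bounded, the contraction principle applies in a ball of radius $C\mu^2$. Uniqueness for $w\equiv1$ shows that $Y$ does not depend on $w$. The last assertion follows by subtracting the equations for two values of the parameters and using \eqref{lip}.
\end{proof}

\subsection{The equations on the blocks}

From now on $\alpha\in I$. Put $\tilde F(z):=F(Y(\tau,\alpha,z))$. For a block $B$ let
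\[
d_B(l):=\min\{d(l\pm l')\mid(l',j')\in B\}.
\]
Let $z_B$ be the part of $z$ on $B$. Let $z^B$ be obtained from $z$ by deleting all the sites with $d_B(l)<h_B$. Define
\[
R_B:=\tilde F_B(z^B),\qquad M_B:=\int_0^1\tilde F'(z^B+\theta z_B)_{BB}\,d\theta,\qquad A_B:=D_B+\chi_BM_B .
\]
Here $\chi_B=1$ if $B$ is a band. We have
\begin{equation}\label{schur}
\tilde F'_{BB}=F'_{BB}-F'_{B\cT}\,\mathcal L^{-1}\chi\,F'_{\cT B}.
\end{equation}
So $A_B$ is a real symmetric matrix for real data.

The next lemma is the gain that compensates for the small divisors.

\begin{lemma}\label{gain}
If $\lambda\in\{1,2\}$ and $|z|_\lambda\le\mu^3$, then $|R_B|_\lambda\le Ce^{-\sqrt{h_B}/2}$.
\end{lemma}

\begin{proof}
Let $\sigma(l):=(\sqrt{h_B}-\sqrt{d_B(l)})_+$ and $w:=w_\lambda e^{\lambda\sigma/2}$. If $d(l_1)\le d(l_2)$, then
\[
\sqrt{d(l_1+l_2)}\le\sqrt{d(l_2)}+\tfrac12\sqrt{d(l_1)},\qquad\sigma(l_1+l_2)\le\sigma(l_2)+\sqrt{d(l_1)} .
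\]
So $w$ is a weight. Since $\sigma(0)=0$, we have $\sigma\le\sqrt d$ and $w\le w_3$. On the support of $z^B$ we have $w=w_\lambda$. Lemma \ref{tame} therefore gives $\|\tilde F(z^B)\|_w\le C$. Finally, $w=w_\lambda e^{\lambda\sqrt{h_B}/2}$ on $B$.
\end{proof}

Let $\psi_B(\xi):=\xi/\max\{\xi^2,\gamma_B^2\}$. For real $z$ consider the modified equations
\begin{equation}\label{mod}
z_B=-\chi_B\,\psi_B(A_B)R_B\qquad\text{for every block }B.
\end{equation}

\begin{lemma}\label{fix}
System \eqref{mod} has a solution $z(\tau,\alpha)$. For this solution, $|Y-Y^0|_2$ and the Lipschitz constant of $Y-Y^0$ in $|\ |_1$ are $O(\mu^\infty)$. Moreover,
\begin{equation}\label{MB}
M_B=\operatorname{diag}\big(F'(Y^0)_{kk}\big)_{k\in B}+O(\mu^\infty),
\end{equation}
where the remainder has Lipschitz constant $O(\mu^\infty)(1+l/L)^2$.

If $\Om\in\cD_\gamma$ and no $A_B$ has an eigenvalue in $(-\gamma_B,\gamma_B)$, then \eqref{red} holds at every site except possibly $(L,J)$.
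\end{lemma}

\begin{proof}
We have $|\psi_B|\le\gamma_B^{-1}$. On symmetric matrices, $\psi_B$ is Lipschitz with constant $\gamma_B^{-2}$ in the Hilbert--Schmidt norm. On a band, $w_1$ and $w_2$ vary by a factor at most $Ce^{\sqrt{h_B}/20}$. The maps $R_B$ and $M_B$ are holomorphic in $z$.

So, by Lemma \ref{gain} and Cauchy's estimates, the right side of \eqref{mod} and its Lipschitz constant in $z$ are at most $h_B^Ce^{-\sqrt{h_B}/4}$ on the ball $|z|_\lambda\le\mu^3/2$, for $\lambda=1,2$. By Lemma \ref{geo}(c), the sum of these bounds over $B$ is $O(\mu^\infty)$. Hence \eqref{mod} is a contraction in both norms, and $|z|_2=O(\mu^\infty)$.

Now fix $z$ in the ball for $\lambda=2$ and vary $(\tau,\alpha)$. By \eqref{lip} and Lemma \ref{tame}, $\chi_B\psi_B(A_B)$ has Lipschitz constant at most $h_B^Cd(l)^2$. The factor $d(l)^2$ is absorbed in passing from $|R_B|_2$ to $|R_B|_1$. By Lemma \ref{tame}, the Lipschitz constant of $R_B$ in $|\ |_1$ is at most $\mu^{-C}e^{-\sqrt{h_B}/2}$. Summing over $B$, we see that $z(\tau,\alpha)$ has Lipschitz constant $O(\mu^\infty)$ in $|\ |_1$.

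The same then holds for $X:=Y-Y^0$, and also when $z$ is replaced by $z^B+\theta z_B$. Indeed, write the tame equations in terms of $X$. At $X=0$ their error has Lipschitz constant $O(\mu^\infty)$ in $|\ |_1$, because it is supported on near sites. By Cauchy's estimates, the rest has Lipschitz constant at most $\mu^{-C}|X|_2$ in the parameters.

Each site of a block is at $d$-distance at least $c/\mu$ from $\cT$ and from the other sites of that block. So, by \eqref{dec} and \eqref{lip}, the last term of \eqref{schur} and the off-diagonal part of $F'_{BB}$ obey the bounds claimed for the remainder in \eqref{MB}. So does $F'(Y)_{kk}-F'(Y^0)_{kk}$, by the estimates on $X$. This proves \eqref{MB}.

Finally, under the stated conditions, \eqref{mod} reads $A_Bz_B=-\chi_BR_B$. If $\chi_B=0$, then $z_B=0$ and \eqref{red} holds on $B$. Otherwise $z=z^B+z_B$. For a far site this follows from Lemma \ref{geo}(b), and for a band from \eqref{det} and the choice of $L_*$. Hence $\tilde F_B(z)=R_B+M_Bz_B$, and again \eqref{red} holds on $B$.
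\end{proof}

\subsection{Choice of the amplitude}

\begin{proof}[Proof of Lemma \ref{key}]
By \eqref{E} and Lemma \ref{fix}, the equation at $(L,J)$ reads $\tau=\tilde m(\alpha)+E^*(\tau,\alpha)$, where $E^*$ and its Lipschitz constants are $O(\delta)$. It defines a Lipschitz function $\tau(\alpha)$ on $I$, with
\[
\tau'(\alpha)=\tilde m''(0)\,\alpha+O(\delta)\quad\text{almost everywhere}.
\]
For large $K$ this function is monotone and $|\tau'|\ge c\delta$.

Fix a block $B$. By \eqref{MB} and Lemma \ref{avg}(ii), $\|M_B\|\le C\mu$. So $A_B$ can have a small eigenvalue only on the subinterval of $I$ where $|D_k|\le\delta$ on $B$. There, by \eqref{Ek} and \eqref{MB},
\[
\frac{dA_B}{d\alpha}=\mu\operatorname{diag}\Big(m''(0)\,\alpha-\frac{l^2}{L^2}\,\tilde m''(0)\,\alpha\Big)+O\big(\mu\delta(1+l/L)^2\big).
\]
Apply \eqref{det} to $k\in B$ and $(L,J)$. It shows that either $l/L\le C\delta$ or $l/L\ge c/\delta$. In each case one of the two terms dominates the other.

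Now fix $K$ large, and then $\delta$ small. Since $m''(0)\tilde m''(0)\ne0$, the matrix $dA_B/d\alpha$ is definite, of constant sign, with eigenvalues of modulus at least $c\mu\delta$. So each ordered eigenvalue of $A_B$ is monotone, and lies in $(-\gamma_B,\gamma_B)$ on a set of measure at most $C\gamma_B/(\mu\delta)$. By \eqref{sum}, the total excluded measure is $O(\mu^3/\delta)=O(\delta^5)$.

The remaining $\alpha\in I$ form a compact set of measure at least $\delta/2$. Its image $\mathcal O$ under $\alpha\mapsto\tau\mapsto\Om$ has measure at least $c\mu\delta^2L^{-2}$. For $\Om\in\mathcal O\cap\cD_\gamma$ all the equations \eqref{red} hold. The resulting solution satisfies $\|u-\delta\bar v\|_1\le C\delta^2$ and $u_{(L,J)}=\delta\alpha\ge\delta^2$.
\end{proof}

\section{Case of one leading power}\label{s3}

We begin the proof of Proposition \ref{p2}. Write $v=\eta(t+nx)-\eta(t-nx)$, with $\eta$ odd, and put $\Gamma_q:=\la H_q\ra$. This does not depend on $n$, and it vanishes for odd $q$.

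As $n\to\infty$, $\square^{-1}$ tends to zero in norm on the nonzero time modes. On the zero mode it is the compact operator $(-\partial_{xx})^{-1}$. By the Riemann--Lebesgue lemma,
\[
G\to\frac{\la a_r\ra}{r+1}\Gamma_{r+1}-\frac\kappa2\Gamma_p^2,\qquad
M\to r\la a_r\ra\Gamma_{r-1}-\kappa p(p-1)\Gamma_{p-2}\Gamma_p .
\]
These polynomials and their gradients converge uniformly on bounded complex sets. By the implicit function theorem, it suffices to find a twist solution of the limit problem with minimal period $2\pi$. If $p=r$ and $a_r$ is constant, the limit problem is exact for every $n$.

Let $N_q(t):=\la(\eta(t)-\eta(\cdot)+y)^q\ra$. The limit of \eqref{bif} is
\begin{equation}\label{ode}
s\ddot\eta+\la a_r\ra N_r-p\kappa\,\Gamma_pN_{p-1}=0 .
\end{equation}
It has the form $\ddot\eta+U'(\eta)=0$, where $U$ is an even polynomial whose coefficients depend on moments of $\eta$ and $y$. In these terms $sM=\la U''(\eta)\ra$. Expanding in $\alpha$, with $\la e^2\ra=\frac14$ and $\la e^4\ra=\frac9{64}$, we find
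\begin{equation}\label{diff}
s\big(m(\alpha)-\tilde m(\alpha)\big)=\frac{\alpha^2}{32}\la U''''(\eta)\ra+O(\alpha^4).
\end{equation}

In cases (A) and (B), equation \eqref{ode} reads
\begin{equation}\label{pure}
\ddot\eta+\lambda N_{q-1}=0 .
\end{equation}
In case (A), $q=r+1$ and $\lambda$ is a positive constant. In case (B), $q=p$ and $\lambda=p\kappa\Gamma_p$.

\subsection{Existence and non-degeneracy}

Let $y=0$. Call an even polynomial $P$ \emph{admissible} if $P(\xi)/(1-\xi^2)>0$ on $[0,1]$. To such a $P$ we associate the probability density $\rho$ on $(0,1)$ proportional to $P^{-1/2}$, and its even moments $\nu_j:=\int\xi^j\rho$. Put
\begin{equation}\label{Pq}
P_q(\xi):=\sum_{k=2,4,\dots,q}\binom qk\nu_{q-k}\,(1-\xi^k).
\end{equation}

Consider functions $\eta$ that are odd, even about $\pi/2$, and increasing on $[0,\pi/2]$ from $0$ to some $A>0$. Such an $\eta$ solves \eqref{pure} if and only if $\dot\eta^2=(2\lambda A^q/q)P_q(\eta/A)$, where the $\nu_j$ are the moments of $\eta/A$. In that case $|\eta|/A$ has density proportional to $P_q^{-1/2}$. Conversely, a fixed point of the map $P\mapsto P_q$ gives a solution, and a unique choice of $A$ makes its minimal period $2\pi$.

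\begin{lemma}\label{nd}
For every even $q\ge2$ this map has a unique fixed point. The corresponding solution of \eqref{pure} is non-degenerate.
\end{lemma}

\begin{proof}
Write $P=\sum c_k(1-\xi^k)$, with $c_k>0$. On these coefficient vectors, taken up to a positive factor, we use Hilbert's complete metric $\osc_k\log(c_k/c_k')$, as in \cite{Bi}. Here $\osc$ means supremum minus infimum. The steps $c\mapsto P$ and $\rho\mapsto(\nu_j)$ are linear and positive, so they do not increase the oscillation of the logarithm of a ratio. The step $P\mapsto\rho$ halves it. Hence there is a unique fixed point.

Infinitesimally, a relative variation $g_k=\dot c_k/c_k$ produces
\begin{equation}\label{A}
\varphi:=\frac{\dot\rho}\rho=\text{const}-\frac12\sum_kg_k\frac{c_k(1-\xi^k)}{P},\qquad
(\mathcal Ag)_k:=\frac{\dot\nu_{q-k}}{\nu_{q-k}}=\frac{\int\xi^{q-k}\varphi\rho}{\nu_{q-k}} .
\end{equation}
We have $\osc\mathcal Ag\le\frac12\osc g$, and $\varphi=0$ if $g$ is constant.

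Let $h$ be an odd periodic solution of the linearized equation. We may treat separately its parts that are odd and even about $\pi/2$.

If $h$ is odd about $\pi/2$, the nonlocal terms vanish, and $\ddot h+U''(\eta)h=0$. The constant Wronskian $\dot h\dot\eta-h\ddot\eta$ vanishes at $\pi/2$ and equals $\dot h(0)\dot\eta(0)$ at $0$. So $h=0$.

If $h$ is even about $\pi/2$, then $\eta+\varepsilon h$ is increasing on $[0,\pi/2]$ and solves \eqref{pure} up to $O(\varepsilon^2)$. Multiply the equation by the derivative of this function and integrate from $t$ to $\pi/2$. The energy identity then holds up to a factor $1+O(\varepsilon^2)$. So the variation $g$ of the coefficients in \eqref{Pq} satisfies $g=\mathcal Ag$, whence $\varphi=0$. Thus $h$ is a multiple of $\eta$. The nonlinear term is homogeneous of degree greater than one, so $h=0$.
\end{proof}

\subsection{The twist condition}

\begin{lemma}\label{tw}
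If $q\ge4$, then $s\,m(0)>0$ and $s\,\tilde m''(0)\le s\,m''(0)<0$.
\end{lemma}

\begin{proof}
The polynomial $U$ has nonnegative coefficients. So $s\,m(0)>0$, and by \eqref{diff} it remains to prove that $s\,m''(0)<0$.

For $y=\alpha e$, the continued solution is still even about $\pi/2$, by uniqueness. It is described by \eqref{Pq}, with $\nu_j$ replaced by
\[
\nu_j+\varepsilon j(j-1)\nu_{j-2}+O(\varepsilon^2),\qquad\varepsilon:=\alpha^2/(8A^2).
\]
Differentiating at $\varepsilon=0$ we get $g=g^0+\mathcal Ag$, where
\[
g^0_{q-j}:=j(j-1)\nu_{j-2}/\nu_j\quad(j\ge2),\qquad g^0_q:=0 .
\]

Since $\rho$ is increasing, so is the sequence $(j+1)\nu_j$, while $\nu_j$ decreases. Therefore
\[
j(j-1)\le g^0_{q-j}\le j(j+1),
\]
and $g^0_k$ is strictly decreasing in $k$.

The operator $\mathcal A$ preserves non-increasing sequences. Indeed, $(1-\xi^{k'})/(1-\xi^k)$ increases with $\xi$ when $k'>k$. So the convex combination in \eqref{A} shifts to larger $k$ as $\xi$ grows, and $\varphi$ is non-decreasing. The average of $\varphi$ against $\xi^j\rho/\nu_j$ is then non-decreasing in $j$. Summing the Neumann series modulo constants, we conclude that $g_k$ is strictly decreasing.

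Because the period is $2\pi$,
\[
sM=\la U''(\eta)\ra=\frac2{\pi^2}I_0I_2,\qquad I_0:=\int_0^1P^{-1/2},\quad I_2:=\int_0^1(-P'')P^{-1/2}.
\]
Moreover
\[
\frac1k\frac{\partial(I_0I_2)}{\partial c_k}=I_0^2\,(k-1)\nu_{k-2}-\frac12\int_0^1\frac{1-\xi^k}k\,(I_2-I_0P'')\,P^{-3/2}d\xi .
\]
This is strictly increasing in $k$, since $P''<0$ and $(1-\xi^k)/k$ is strictly decreasing in $k$.

The numbers $c_k\partial_{c_k}(I_0I_2)$ have sum zero, because $I_0I_2$ is homogeneous of degree $0$. So they are first negative and then positive, with at most one zero in between. There are at least two of them, as $q\ge4$. Since $g_k$ is strictly decreasing, $\sum g_kc_k\partial_{c_k}(I_0I_2)<0$. This means $s\,m''(0)<0$.
\end{proof}

This proves Proposition \ref{p2} in case (A), and in case (B) with $p\ge4$.

\subsection{The quadratic nonlinearity}

Consider case (B) with $p=2$. Rescaling, we may take $a_2=1$. The limit solution is a multiple of $\sin t$. It is non-degenerate by Lemma \ref{nd}, but it has no twist, so we compute the correction in $n^{-2}$.

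The term in $a_3$ drops out of $G$ and $M$ by symmetry. With $S:=\la y^2\ra=\alpha^2/4$,
\[
G=-\tfrac12\la(v^2+S)\,\square^{-1}(v^2+S)\ra,\qquad m=\tilde m=2\mathcal V'(S),
\]
where $\mathcal V(S)$ is the critical value of $\frac12\la v_t^2\ra+G$.

In the variable $\eta$, the difference between $G$ and its limit is $n^{-2}$ times a fixed polynomial. For the quartic term this is \cite[Lemma 4.8]{BB2}, recalled in \cite[Section 3]{BaB}. For the other terms it follows from $\square^{-1}1=x(\pi-x)/2$.

On the first mode $v^2=\zeta(1+\cos2t)(1-\cos2nx)$, where $\zeta:=\la v^2\ra$. Writing $\phi:=1-\cos2nx$, we have
\[
\square^{-1}\phi=\frac{x(\pi-x)}2+\frac{\phi}{4n^2},\qquad
\square^{-1}(\phi\cos2t)=\Big(\frac{(x-\pi/2)\sin2nx}{4n}-\frac\phi{4n^2}\Big)\cos2t,
\]
the second formula holding modulo $V_n$. Hence, on the first mode,
\[
\tfrac12\la v_t^2\ra+G=\frac\zeta2-\frac{\pi^2}{24}(\zeta+S)^2-\frac1{n^2}\Big(\frac{25}{128}\zeta^2+\frac14\zeta S\Big).
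\]
For $n=\infty$ the critical point is $\zeta=6/\pi^2-S$, and $\mathcal V$ is affine. First order perturbation of the critical value then gives
\[
\mathcal V'(0)=-\tfrac12+O(n^{-2}),\qquad\mathcal V''(0)=\frac7{64n^2}+O(n^{-4}).
\]
So for large $n$ we have a twist solution, and case (B) is complete.

\section{Case of two competing powers}

Let $r=2p-1$ and $\kappa>0$. After rescaling $\eta$, equation \eqref{ode} becomes
\begin{equation}\label{th}
\ddot\eta+\cos\vartheta\,N_{2p-1}+\sin\vartheta\,\Gamma_pN_{p-1}=0,
\end{equation}
where $(\cos\vartheta,\sin\vartheta)$ is a positive multiple of $s(\la a_r\ra,-p\kappa)$. Thus $\beta=-\cot\vartheta$. The choice $s=\operatorname{sign}(\beta-\frac12)$, with $\beta\ne\frac12$, places $\vartheta$ in the interval
\[
\Theta:=(-\arctan2,\ \pi-\arctan2).
\]
For $p=2$ we enlarge $\Theta$ to $(-\pi/2,\pi-\arctan2)$, to include $s=1$ with $0<\beta\le\frac12$.

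As in Section \ref{s3}, we obtain solutions from the finite dimensional analytic system
\begin{equation}\label{fd}
\nu_j=\frac{\int_0^1\xi^jP^{-1/2}}{\int_0^1P^{-1/2}}\quad(j=2,4,\dots,2p),\qquad P:=\cos\vartheta\,P_{2p}+2\sin\vartheta\,\Gamma_pP_p .
\end{equation}
Here $P$ must be admissible, and now $\Gamma_q=\sum_{k\text{ even}}\binom qk\nu_k\nu_{q-k}$. The identity $\int_0^1(\xi P^{1/2})'=0$ gives
\begin{equation}\label{vir}
\int_0^1P\rho=\frac p2\big(\cos\vartheta\,\Gamma_{2p}+\sin\vartheta\,\Gamma_p^2\big).
\end{equation}

\begin{lemma}\label{cpt}
The solutions of \eqref{fd} with $\vartheta$ in a compact subset of $\Theta$ form a compact set.
\end{lemma}

\begin{proof}
We use two inequalities, valid for the moments of any probability measure on $[0,1]$. The first is
\begin{equation}\label{her}
\Gamma_p^2\le\tfrac12\Gamma_{2p}.
\end{equation}
To see it, take three independent points distributed according to the symmetrized measure. Let $X_1,X_2,X_3$ be the $p$th powers of their mutual distances. The largest $\sqrt{X_i}$ is at least the sum of the other two, so $\sum X_i^2\ge2\sum_{i<j}X_iX_j$. Take expectations, and use Jensen's inequality conditionally on the common point.

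For the second, let $\hat P_q:=P_q/|P_q'(1)|$. Then
\begin{equation}\label{jen}
\hat P_p\ge(1-\xi^p)/p>\hat P_{2p}\qquad(0\le\xi<1).
\end{equation}
The left inequality holds because $(1-\xi^k)/k$ decreases in $k$. The right one is Jensen's inequality for the concave function $k\mapsto1-\xi^k$. Indeed, the weights $\binom{2p}k\nu_{2p-k}$, for even $0\le k\le2p$, have mean at least $p$, and they are not concentrated at $k=p$.

Now take a sequence of solutions with $\vartheta$ converging in $\Theta$. We may assume that the measures $\rho\,d\xi$ converge, and that $P$, normalized, tends to $P_*=\lambda_1\hat P_{2p}+\lambda_2\hat P_p$ with $(\lambda_1,\lambda_2)\ne0$. We must show that $P_*$ is admissible.

If it is not, it has a multiple zero in $[0,1]$. Then the integral of the normalized $P^{-1/2}$ diverges. So the limit measure is carried by the multiple zeros of $P_*$, and the right side of \eqref{vir} vanishes in the limit.

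Suppose $\lambda_2\ge0$. Since $P_*'(1)\le0$, we have $\lambda_1+\lambda_2\ge0$. By \eqref{jen}, necessarily $\lambda_1+\lambda_2=0$, and the only zero of $P_*$ is $1$. The limit measure is the Dirac mass at $1$, for which $\Gamma_p^2=\frac12\Gamma_{2p}$. Together with $\sin\vartheta\ge0$, this forces $\vartheta=\pi-\arctan2$, which is excluded.

Suppose $\lambda_2<0$, so that $\sin\vartheta\le0$. If $\vartheta>-\arctan2$, then \eqref{vir} and \eqref{her} show that the limit measure is the Dirac mass at $0$. The same holds for $p=2$ on the enlarged interval, because $P_*/(1-\xi^2)$ is then increasing. But in that case $\Gamma_p=0$, and so $\lambda_2=0$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p2}]
We use analytic continuation in the manner of Dancer \cite{Da}; see also \cite[Chapters 7 and 9]{BT}. For a real analytic system of $N$ equations in $N+1$ unknowns, the closure of the set of solutions where the Jacobian has full rank is locally a finite union of analytic arcs. Consequently the arc through such a solution extends to an analytically parametrized curve of solutions, which is either a closed loop or leaves every compact set in both directions.

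At $\vartheta=0$, by Lemma \ref{nd} and its proof with $q=2p$, system \eqref{fd} has exactly one solution, and its Jacobian in the moments is invertible there. The curve through this solution therefore meets $\vartheta=0$ exactly once, and transversally. So it is not a loop. By Lemma \ref{cpt}, $\vartheta$ takes every value in $\Theta$ along it.

Along the curve, the solution $\eta$ of \eqref{th} with minimal period $2\pi$ depends analytically on the parameter. After applying $(-\partial_{tt})^{-1}$, its linearized operator is an analytic family of compact perturbations of the identity. This family is invertible at $\vartheta=0$. By the analytic Fredholm theorem it is invertible outside a discrete set, and $m(0)m''(0)\tilde m''(0)$ is meromorphic in the parameter. By Lemma \ref{tw}, this function does not vanish at $\vartheta=0$.

Hence $\eta$ is a twist solution except at countably many points of the curve. Let $\mathcal E_p$ consist of $\frac12$ and of the values of $\beta=-\cot\vartheta$ at these points. This proves Proposition \ref{p2} in case (C), and completes the proof of Theorem \ref{thm}.
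\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} T. Alazard, C. Shao, \emph{KAM via standard fixed point theorems}, arXiv:2312.13971.
\bibitem{AK} G. Arioli, H. Koch, \emph{Families of periodic solutions for some Hamiltonian PDEs}, SIAM J. Appl. Dyn. Syst. 16 (2017), 1--15.
\bibitem{BaB} P. Baldi, M. Berti, \emph{Periodic solutions of nonlinear wave equations for asymptotically full measure sets of frequencies}, Rend. Lincei Mat. Appl. 17 (2006), 257--277; arXiv:math/0512053.
\bibitem{BP} D. Bambusi, S. Paleari, \emph{Families of periodic solutions of resonant PDEs}, J. Nonlinear Sci. 11 (2001), 69--87.
\bibitem{BB1} M. Berti, P. Bolle, \emph{Periodic solutions of nonlinear wave equations with general nonlinearities}, Comm. Math. Phys. 243 (2003), 315--328; arXiv:math/0211310.
\bibitem{BB2} M. Berti, P. Bolle, \emph{Multiplicity of periodic solutions of nonlinear wave equations}, Nonlinear Anal. 56 (2004), 1011--1046.
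\bibitem{BB3} M. Berti, P. Bolle, \emph{Cantor families of periodic solutions for completely resonant nonlinear wave equations}, Duke Math. J. 134 (2006), 359--419.
\bibitem{BB4} M. Berti, P. Bolle, \emph{Cantor families of periodic solutions for wave equations via a variational principle}, Adv. Math. 217 (2008), 1671--1727.
\bibitem{Bi} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957), 219--227.
\bibitem{BT} B. Buffoni, J. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.
\bibitem{Ca} J. W. S. Cassels, \emph{Some metrical theorems in Diophantine approximation I}, Proc. Cambridge Philos. Soc. 46 (1950), 209--218.
\bibitem{CW} W. Craig, C. E. Wayne, \emph{Newton's method and periodic solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 46 (1993), 1409--1498.
\bibitem{Da} E. N. Dancer, \emph{Global structure of the solutions of non-linear real analytic eigenvalue problems}, Proc. London Math. Soc. 27 (1973), 747--765.
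\bibitem{FM} F. Ficek, M. Maliborski, \emph{Periodic solutions for the 1d cubic wave equation with Dirichlet boundary conditions}, arXiv:2407.16507.
\bibitem{GMP} G. Gentile, V. Mastropietro, M. Procesi, \emph{Periodic solutions for completely resonant nonlinear wave equations with Dirichlet boundary conditions}, Comm. Math. Phys. 256 (2005), 437--490.
\end{thebibliography}

\end{document}
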